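# Linearly stable shear flows that are nonlinearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that linear stability does not imply nonlinear stability for the two-dimensional Euler equations, and that it fails to do so on an open set of smooth shear flows in a periodic channel. These flows have no eigenvalues and no embedded eigenvalues. Their linearized evolution is bounded in $L^2$ and exhibits inviscid damping. Nevertheless, vorticity perturbations that are arbitrarily small in $W^{1,p}\subset L^\infty$ produce a transverse velocity of fixed size in $L^2$. This happens on the stable side of the linear threshold of every generic jet that has such a threshold. The mechanism is a self-similar pair of nonlinear critical layers which bifurcates from an embedded eigenvalue and survives its disappearance.

## 1. Introduction

Let $\mathbb T=\mathbb R/(2\pi/\alpha)\mathbb Z$. An Euler flow in $\mathbb T\times(-1,1)$ with velocity $(U(y)+\psi_y,-\psi_x)$ and $\psi=0$ on the walls satisfies
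$$\partial_t\omega+\mathcal L\omega+\{\psi,\omega\}=0,\qquad \psi=\Delta^{-1}\omega,\qquad \mathcal L=U\partial_x-U''\partial_x\Delta^{-1},\tag{1.1}$$
where $\{f,g\}=f_yg_x-f_xg_y$.

A *jet* is a function $U\in C^\infty[-1,1]$ whose only critical point is a nondegenerate interior maximum $y_0$. Jets carry the $C^5$ topology. For $k>0$ and $\operatorname{Im}c\ge0$, $c\neq\max U$, put
$$A(k,c)=\Delta_k-\frac{U''}{U-c}:\ H^1_0\to H^{-1},\qquad \Delta_k=\partial_y^2-k^2 .$$
For real $c$, the quotient means the boundary value $\frac1{U-c}=\mathrm{p.v.}\frac1{U-c}+i\pi\delta(U-c)$.

If $A(k,c)$ has a kernel, we call $c$ an *eigenvalue* when $\operatorname{Im}c>0$, and an *embedded eigenvalue* when $c$ is real. The latter is the notion of [WZZ19, RZ], also called a generalized embedded eigenvalue. The pair $(U,\alpha)$ is *spectrally stable* if neither occurs for any $k\in\{\alpha,2\alpha,\dots\}$.

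Throughout, $\|\cdot\|$ is the $L^2$ norm, $f_{\neq}$ is $f$ minus its $x$-average, and $p\in(2,\infty)$ is fixed but arbitrary.

**Theorem 1.** *Let the jet $U_*$ have an embedded eigenvalue $c_*$ at wavenumber $\alpha_*$. Suppose that $U_*=c_*$ at two interior points, and that $U_*''\ne0$ at one of them at least. Then every spectrally stable pair $(U,\alpha)$ sufficiently close to $(U_*,\alpha_*)$ has the following properties.*

*(a) Linear stability and damping. Solutions of $\partial_t\omega+\mathcal L\omega=0$ satisfy*
$$\sup_{t\ge0}\|\omega(t)\|^2+\int_0^\infty\|\nabla\psi_{\neq}\|^2dt\le C\|\omega(0)\|^2 .$$

*(b) Nonlinear instability. There is $\varepsilon_0>0$ such that for every $\delta>0$ some smooth solution of (1.1) satisfies*
$$\|\omega(0)\|_{W^{1,p}}<\delta,\qquad \sup_{t>0}\|\psi_x(t)\|\ge\varepsilon_0 .$$

*(c) Algebraic escape. There is a solution of (1.1) with bounded vorticity such that, as $t\to-\infty$, $\|\omega(t)\|=O(|t|^{-3/2})$ and $t^2\|\psi_x(t)\|$ has a positive limit.*

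By (b), the flow is Lyapunov unstable in the energy norm and in every $L^q$ norm of the vorticity, $1\le q\le\infty$. The perturbed solution even leaves a fixed neighbourhood of the set of all shear flows.

**Theorem 2.** *Let $U$ be a jet with $U(\pm1)=0$ which takes distinct values at distinct zeros of $U''$ and has an eigenvalue at some wavenumber. Then there is a largest wavenumber $\alpha_*$ with an eigenvalue or embedded eigenvalue. There is $\varepsilon>0$ such that, for each $\alpha\in(\alpha_*,\alpha_*+\varepsilon)$, all pairs in a neighbourhood of $(U,\alpha)$ are spectrally stable and satisfy (a)–(c).*

*The hypotheses hold for $U=\cos2y-\cos2+\mu\sin\pi y$ with $\mu\neq0$ small.*

### Previous results

Arnold [A] proved nonlinear stability when a conserved quadratic form is definite. Exponential linear instability implies nonlinear instability under various hypotheses [G, BGS, L04].

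For spectrally stable shear flows, linear inviscid damping is due to Wei, Zhang and Zhao [WZZ18, WZZ19]. Sharper results for non-monotone flows are in [IIJ, BCJ]. Nonlinear damping is known for Gevrey perturbations of suitable monotone flows [BM, IJ, MZ].

Ren and Zhang [RZ], whose paper was our starting point, determined how an embedded eigenvalue changes the linear dynamics of the flow $\tanh y$. Li, Ren, Wang and Zhang [LRWZ] showed that embedded eigenvalues of monotone flows cause growth in the linearized equation.

Several kinds of instability without growing modes are known. They concern strong norms of the vorticity [K, DEJ, DM], the $L^\infty$ norm near discontinuous vorticities [EFN], or failure of damping [LZ]. To our knowledge, no smooth shear flow with bounded linearized evolution was known to be unstable in $L^2$ of the vorticity. Theorem 2 gives an open set of them.

The mechanism has non-rigorous antecedents. Hickernell [H] derived a cubic amplitude equation with memory for singular neutral modes, and such equations have self-similar explosive solutions [GL]. Their relevance to asymmetric jets is discussed in [BMT]. Nonlinear instability of linearly stable two-species plasmas was predicted by Dupree and observed numerically [BTD].

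We make no claim about monotone flows, or about perturbations that are small in higher Sobolev norms.

### Outline

Near each of the two points where $U=c$, we seek a vorticity perturbation proportional to
$$|t|^{-1}W\big(x-ct+\gamma\log|t|,\ |t|(U-c)\big),\qquad t\to-\infty .$$
At this scaling the nonlinearity remains as strong as the linear damping, although the perturbation tends to zero. Near an embedded eigenvalue the damping is weak, and a cubic term can balance it (§3). This yields an approximate solution (§4). The error grows more slowly than that solution, except in finitely many directions (§5). These are removed by topological shooting (§6), as in blow-up constructions [BK].

**Notation.** Pairings $\langle\cdot,\cdot\rangle$ are bilinear. Integrals over $\mathbb T$ are averages, and $f_k$ is the coefficient of $e^{ikx}$. The smooth even function $\theta$ vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Wavenumbers stay away from $0$. On $H_0^1(-1,1)$ we use $\|f\|_k^2=\|f'\|^2+k^2\|f\|^2$, with dual norm $\|\cdot\|_{-k}$.

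## 2. Linear theory

We need the limiting absorption principle of [WZZ19] uniformly in $k$ and $U$. We prove this version by their compactness method.

Put $[f]=\|f\|^{1/2}\|f'\|^{1/2}$. This controls the $L^1$ norm of the Fourier transform of $f$. The transform of $1/(v-c)$ is a bounded exponential on a half-line. Hence, uniformly in $c$ and including boundary values,
$$\Big|\int_{\mathbb R}\frac{fg}{v-c}\,dv\Big|\lesssim[f][g].\tag{2.1}$$
If the smooth function $\chi$ vanishes near $y_0$, the substitution $v=U(y)$ gives
$$\Big|\int\frac{\chi fg}{U-c}\,dy\Big|\lesssim[f][g]\le k^{-1}\|f\|_k\|g\|_k,\qquad f,g\in H_0^1.\tag{2.2}$$

So $A(k,c)$ is a symmetric compact perturbation of $\Delta_k$ when $c\ne\max U$. The same representation shows that it is norm continuous in $(U,k,c)$ and locally $C^{1/4}$ in $c$. For the dependence on $U$, note that after the substitution the numerator is bounded in $H^1$ and continuous in $U$ with values in $L^2$, uniformly for bounded $f,g$.

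**Lemma 2.1.** *Let $c$ be real.*

*(i) If $U\ne c$ on $(a,b)$ and $\phi\in H_0^1(a,b)$ solves $A\phi=0$ there, then $\phi=0$.*

*(ii) If $c\neq\max U$, an element of $\ker A$ that vanishes on an interval is zero.*

*(iii) In Theorem 1, let $y_1<y_2$ be the two points. Then $U_*''(y_1)U_*''(y_2)<0$, and $\ker A(\alpha_*,c_*)$ is spanned by a function $\phi$ with $\phi(y_1)=1$ and $\phi(y_2)\notin\mathbb R$.*

*Proof.* (i) For $\eta\in C_c^\infty(a,b)$,
$$\int|\eta'|^2+\frac{U''|\eta|^2}{U-c}=\int(U-c)^2\Big|\Big(\frac\eta{U-c}\Big)'\Big|^2\ge0 .$$
By Hardy's inequality the left side is nonnegative on $H_0^1(a,b)$. Hence $k^2\|\phi\|^2\le0$.

(ii) Suppose $\phi$ vanishes on one side of a point $y_1$ where $U=c$. Hardy's inequality gives $\phi\in H^2$ near $y_1$, so $\phi'(y_1)=0$. The equation gives $|\phi''(y)|\lesssim\sup_{[y_1,y]}|\phi'|$. Thus $\phi$ also vanishes on the other side near $y_1$. Elsewhere, ordinary ODE uniqueness applies.

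(iii) By (ii), $\phi\mapsto\phi'(-1)$ is injective on the kernel. If $\phi(y_j)=0$, then (i), applied between $y_j$ and the adjacent wall, and (ii) give $\phi=0$. So both values are nonzero. The imaginary part of $\langle A\phi,\bar\phi\rangle=0$ reads
$$\sum_jU_*''(y_j)|\phi(y_j)|^2/|U_*'(y_j)|=0,$$
which gives the signs. If both $\phi(y_j)$ were real, (i) would give $\operatorname{Im}\phi=0$ on all three subintervals. The imaginary part of the equation would then give $U_*''(y_j)\phi(y_j)=0$, a contradiction. ∎

**Lemma 2.2.** *Let $U_n\to U$ be jets, $\inf k_n>0$, $\operatorname{Im}c_n\ge0$ and $c_n\ne\max U_n$. Suppose $\phi_n,f_n\in H_0^1$ satisfy*
$$A_n(k_n,c_n)\phi_n=\frac{f_n}{U_n-c_n},\qquad\|\phi_n\|_{k_n}=1,\qquad\|f_n\|_{k_n}\to0 .$$
*Then a subsequence of $(k_n,c_n)$ converges to some $(k,c)$, and $c$ is an eigenvalue or embedded eigenvalue of $U$ at $k$.*

*Proof. A model problem.* For $\kappa>0$, $\operatorname{Im}b\le0$ and $b\neq0$, put
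$$Q(u,\eta)=\int_{\mathbb R}u'\eta'+\kappa^2u\eta+\frac{2u\eta}{z^2-b},\qquad N(u)^2=\int_{\mathbb R}|u'|^2+\kappa^2|u|^2+\frac{2|u|^2}{z^2+|b|}.$$
We claim that $N(u)\le C\sup_{N(\eta)\le1}|Q(u,\eta)|$ with an absolute constant.

By scaling we may take $|b|=1$. If the claim fails, there are $(u_n,\kappa_n,b_n)$ with $N(u_n)=1$ and $Q(u_n,\cdot)\to0$. We may assume $b_n\to b$ and $u_n\rightharpoonup u$ in the space normed by $N$ with $\kappa=0$.

The potential $V_b=2/(z^2-b)-2/(z^2+1)$ is $O(z^{-4})$ at infinity. By (2.1) it defines a compact form on this space, continuous in $b$. Thus $\int V_b|u|^2=-1$. It follows that $u\ne0$, that $b\ne-1$, and that $\kappa_n$ is bounded. In the limit $Q(u,\cdot)=0$, for some $\kappa\ge0$.

If $\operatorname{Im}b<0$, then $\operatorname{Im}Q(u,\bar u)=0$ gives $u=0$. If $b=1$, it gives $u(\pm1)=0$. Testing with $\bar u1_{z>1}$ then gives $u=0$ for $z>1$, and $u\equiv0$ as in Lemma 2.1(ii). This contradiction proves the claim.

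*Localization.* Let $A\phi=f/(U-c)$. Near $y_0$ write $U=\max U-z^2$, with $z'(y)>0$. Put $z_0'=z'(y_0)$, $\kappa=k/z_0'$ and $b=\max U-c$. For $u$ supported in $|z|<\rho$,
$$-\langle Au,\eta\rangle=\int\Big(z'u_z\eta_z+\frac{k^2u\eta}{z'}-\frac{U''u\eta}{z'(z^2-b)}\Big)dz .$$
Since $-U''(y_0)=2z_0'^2$, this differs from $z_0'Q(u,\eta)$ by $O(\rho)N(u)N(\eta)$ and a term $\int zm(z)u\eta/(z^2-b)$ with $m\in C^1$. By partial fractions and (2.1), that term is $O([u]N(\eta))$. Fixing $\rho$ small, we get
$$N(u)\lesssim\|Au\|_{-k}+\|u\|.$$

Apply this to $u=\zeta(\phi+f/U'')$, where $\zeta$ is a cutoff equal to $1$ near $y_0$. Here $Au=[\Delta_k,\zeta]\phi+\Delta_k(\zeta f/U'')$. Estimate $(1-\zeta)\phi$ from $\Delta_k\phi=(U''\phi+f)/(U-c)$, using (2.2) and $[\phi]\le\epsilon\|\phi'\|+C_\epsilon\|\phi\|$. Locally uniformly in $U$, we obtain
$$\|\phi\|_k+N(u)\lesssim\|f\|_k+\|\phi\| .$$

*The limit.* It follows that $\|\phi_n\|\gtrsim1$. Hence $k_n$ is bounded, and a subsequence of $\phi_n$ has a nonzero weak limit $\phi$. Also $c_n$ is bounded, since otherwise $\Delta_k\phi=0$. Let $c_n\to c$.

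If $c=\max U$, the bound on $N(u_n)$ and Fatou's lemma give $\phi(y_0)=0$. Lemma 2.1(i) then gives $\phi=0$, which is false. So $c\ne\max U$, and $A(k,c)\phi=0$ by continuity. ∎

In particular, **spectral stability is an open condition**. Assume it for the rest of this section.

Let $L_k=U-U''\Delta_k^{-1}$, with transpose $L_k^t$. Their spectra on $L^2$ are real. By Lemma 2.2 and transposition, uniformly for $k\in\{\alpha,2\alpha,\dots\}$ and $\operatorname{Im}c>0$,
$$\|(L_k^t-c)^{-1}f\|_{-k}\lesssim\|f\|_k,\qquad\|A(k,c)^{-1}f\|_k\lesssim\|f\|_{-k}.\tag{2.3}$$
The second bound follows from $A^{-1}\Delta_k=1+\Delta_k^{-1}U''(L_k^t-c)^{-1}$. It extends to real $c\neq\max U$ by continuity.

For a source $q$ on $I=[t_0,t_1]$, let $z$ solve the adjoint problem
$$(\partial_t+U\partial_x)z=-\vartheta,\qquad \vartheta=q-\partial_x\Delta^{-1}(U''z),\qquad z(t_1)=0.\tag{2.4}$$
If $\partial_te+\mathcal Le=f$, then
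$$\int_I\langle e,q\rangle=\langle e,z\rangle(t_0)+\int_I\langle f,z\rangle.\tag{2.5}$$

**Lemma 2.3.** *Let $\chi(y)$ vanish near $y_0$, and let $q\in L^2(I;H_0^1)$ contain only the modes $\pm k\ne0$. With constants independent of $k$ and $I$,*
$$\|\nabla\vartheta\|_{L^2L^2}+k\|z\|_{L^2H^{-1}}+k^2\|\chi z\|_{L^2H^{-1}}+k^{1/2}\|z\|_{L^\infty L^2}\lesssim\|\nabla q\|_{L^2L^2},$$
$$\|z_y\|_{L^\infty L^2}\lesssim k|I|\,\|z\|_{L^\infty L^2}+|I|^{1/2}\|\nabla q\|_{L^2L^2}.$$
*If $q=\chi\tilde q$ with $\tilde q\in L^2H_0^1$, then $k\|z\|_{L^\infty L^2}\lesssim\|\nabla\tilde q\|_{L^2L^2}$.*

*Proof.* Consider the mode $e^{-ikx}$ and extend $q$ by zero in time. For $\operatorname{Im}c>0$ put $\check f(c)=\int e^{-ikct}f\,dt$. Then
$$\check\vartheta=A(k,c)^{-1}\Delta_k\check q,\qquad ik\check z=(L_k^t-c)^{-1}\check q=\check\vartheta/(U-c).\tag{2.6}$$
Plancherel's theorem, (2.2) and (2.3) give the three $L^2_t$ bounds as $\operatorname{Im}c\downarrow0$.

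Integration by parts gives $|\operatorname{Im}\langle U''z,\Delta_k^{-1}\bar z\rangle|\lesssim k^{-1}\|z\|_{-k}^2$. Hence
$$\big|\tfrac d{dt}\|z\|^2\big|\lesssim\|z\|_{-k}^2+|\langle q,\bar z\rangle|.$$
This gives both bounds on $\|z\|_{L^\infty L^2}$. Differentiating (2.4) in $y$ gives the bound on $z_y$. ∎

**Proof of Theorem 1(a).** Lemma 2.3 and (2.5) give $\|\nabla\psi_{\neq}\|_{L^2L^2}\lesssim\|\omega(0)\|$. The vorticity bound follows from
$$-\langle\mathcal L\omega,\omega\rangle=-\int U'''\psi_x\psi_y=O(\|\nabla\psi_{\ne}\|^2).\qquad∎\tag{2.7}$$

## 3. Self-similar critical layers

### 3.1 The profile equation

Let $F(\xi)$ be real with mean zero. On $\mathbb T\times\mathbb R$ put
$$\mathcal D_0=(V-\gamma)\partial_\xi-V\partial_V,\qquad\mathcal D=\mathcal D_0-F\partial_V,$$
and let $\Theta^0_\tau,\Theta_\tau$ be their flows. The function $W=\int_0^\infty e^{-\tau}F\circ\Theta_{-\tau}\,d\tau$ solves
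$$(1+\mathcal D_0)W=F(1+W_V).\tag{3.1}$$

**Lemma 3.1.** *Let $\gamma$ and $\alpha$ range over compact sets not containing $0$, and let $\epsilon=\|F\|_{H^{16}}$ be small. Then*
$$\|W\|_{H^1\cap W^{1,p}}+\|\nabla W\|_{L^\infty_\xi L^2_V}\lesssim\epsilon,$$
$$|W-V^{-1}\partial_\xi^{-1}F|+|W_\xi-V^{-1}F|+|W_V|\lesssim\epsilon V^{-2}\qquad(|V|\ge1).$$
*Moreover, $M=\lim_{R\to\infty}\int_{-R}^RW\,dV$ satisfies $\|M\|_{H^{16+1/4}}\lesssim\epsilon$.*

*Proof. Expansion at infinity.* Define $q_0=0$, $q_1=\partial_\xi^{-1}F$ with mean zero, and
$$q_{n+1}'=\gamma q_n'-(n+1)q_n-(n-1)Fq_{n-1}.$$
The mean of $q_n$ is chosen so that the right side has mean zero. Then $\|q_n\|_{H^{17}}\lesssim_n\epsilon$. Put
$$W^\infty=\theta(V)\sum_{n=1}^Nq_nV^{-n},\qquad E=F-(1+\mathcal D)W^\infty .$$
The recursion gives $\|(1+V^2)^{(N-1)/2}E\|_{H^{16}}\lesssim_N\epsilon$, and
$$W-W^\infty=\int_0^\infty e^{-\tau}E\circ\Theta_{-\tau}\,d\tau.\tag{3.2}$$

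The Jacobian matrix of the field $\mathcal D$ is within $O(\epsilon)$ of a constant matrix with eigenvalues $0,-1$, and its trace is $-1$. Thus
$$|\nabla\Theta_{-\tau}|\lesssim e^{(1+1/(2p))\tau},\qquad\det\nabla\Theta_{-\tau}=e^\tau.$$
So (3.2) converges in $H^1\cap W^{1,p}$.

*Regularity away from $V=0$.* Let $v_0=\frac14\min(1,\min|\gamma|)$. For $R\ge v_0$, the map $\Theta_{-\tau}$ sends $\{|V|>R\}$ into $\{|V|>e^\tau R/2\}$. The standard transport estimate gives $\|g\circ\Theta_{-\tau}\|_{H^{16}}\le e^{C_0\tau}\|g\|_{H^{16}}$, with $C_0$ independent of $N$.

Take $N>C_0+3$, and apply this estimate to $E$ cut off to $|V|>e^\tau R/4$. We get
$$\|W-W^\infty\|_{H^{16}(|V|>R)}\lesssim\epsilon R^{1-N}.$$
This proves the pointwise bounds, and the $L^\infty_\xi L^2_V$ bound on $|V|\ge v_0$.

*The strip $|V|<2v_0$.* Differentiating (3.1) gives $\mathcal DW_V=-W_\xi$. Therefore $\mathcal D(W_V^2)=-2W_VW_\xi\in L^1$. For a cutoff $\zeta(V)$ supported in the strip, $\int\zeta(V-\gamma)W_V^2\,dV$ is consequently $O(\epsilon^2)$ in $W^{1,1}(\mathbb T)$. Since $V-\gamma$ does not vanish there, this bounds $W_V$ in $L^\infty_\xi L^2_V$. Equation (3.1) then bounds $W_\xi$.

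*The average $M$.* We use velocity averaging, in the manner of [DL]. Let $\zeta_0$ be a cutoff equal to $1$ near $\gamma$ and supported in $|V|>v_0$. Put $M_\zeta=\int\zeta W\,dV$, with principal values at infinity.

Suppose $\zeta$ vanishes near $\gamma$, and either $\zeta=1-\zeta_0$ or $\zeta$ is a symbol of order $-1$. Then $\|M_\zeta\|\lesssim\epsilon$. With $\tilde\zeta=\zeta/(V-\gamma)$, equation (3.1) gives
$$M_\zeta'=F\int\tilde\zeta\,dV-M_{\tilde\zeta+(V\tilde\zeta)'}-FM_{\tilde\zeta'}.$$
By induction, $\|M_\zeta\|_{H^{17}}\lesssim\epsilon$.

Finally, $u=\zeta_0W$ satisfies $(V-\gamma)u_\xi=g_0+\partial_Vg_1$, where $u,g_0,g_1$ are $O(\epsilon)$ in $H^{16}$. Split $\int u_k\,dV$ smoothly at $|V-\gamma|=|k|^{-1/2}$, and use the equation on the outer part. This gives
$$\Big|\int u_k\,dV\Big|\lesssim|k|^{-1/4}\big(\|u_k\|+\|g_{0,k}\|+\|g_{1,k}\|\big),$$
which completes the proof. ∎

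### 3.2 The cubic coefficient

Let $\mathcal R=(1+\mathcal D_0)^{-1}$ and $W^0=\mathcal RF$. Since $\Theta^0_\tau(\xi,V)=(\xi+V(1-e^{-\tau})-\gamma\tau,\,e^{-\tau}V)$,
$$W^0_k=F_k\int_0^\infty(1+\eta)^{-2+ik\gamma}e^{-ikV\eta}d\eta,\qquad \mathrm{p.v.}\!\int W_k^0\,dV=\frac{\pi F_k}{|k|}.\tag{3.3}$$
For $k>0$, define the nonlinear part of $M_k$ by
$$\varrho_k[F]=M_k-\pi F_k/k .$$

**Lemma 3.2.** *Each $\varrho_k$ is continuous in $(\gamma,F)$, for the $H^3$ topology on the small ball of $H^{16}$. Let $a$ be small and let $F=fe^{i\alpha\xi}+\bar fe^{-i\alpha\xi}+F^\perp$, with $|f|+\|F^\perp\|_{H^{16}}\lesssim a$ and $\|F^\perp\|_{H^3}\lesssim a^{9/4}$. Then*
$$|\varrho_k|\lesssim k^3a^3,\qquad\varrho_\alpha=-2\pi\alpha J(\alpha\gamma)|f|^2f+O(a^{13/4}).$$
*The function $J$ is continuous and never zero, and $J(-\nu)=\overline{J(\nu)}$. For $\nu>0$ its argument lies in $(0,\pi)$, with limits $0$ as $\nu\to0$ and $\pi$ as $\nu\to\infty$.*

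*Proof.* The transpose $\mathcal R^tg=\int_0^\infty e^{-2\tau}g\circ\Theta^0_\tau\,d\tau$ is bounded on every $H^n$. For $e_k=e^{-ik\xi}$,
$$\mathcal R^te_k=e_k\int_0^1(1-u)^{1-ik\gamma}e^{-ikVu}du,\qquad\|\mathcal R^te_k\|_{H^3}\lesssim k^3.$$
Put $\mathcal Tg=-F\partial_V\mathcal R^tg$. We have $W-W^0=\mathcal R(FW_V)$ with $FW_V\in L^1\cap L^2$. Using this three times gives
$$\varrho_k=\langle W,\mathcal Te_k\rangle=\langle W^0,\mathcal Te_k\rangle+\langle W^0,\mathcal T^2e_k\rangle+\langle W,\mathcal T^3e_k\rangle.$$

By dominated convergence, $W\in L^2$ depends continuously on $(\gamma,F)$. This proves the continuity of $\varrho_k$. The last term is $O(k^3a^4)$, and dropping $F^\perp$ from the other two costs $O(k^3a^{13/4})$. So let $F^\perp=0$.

The functions $\mathcal Te_k$ and $\mathcal T^2e_\alpha$ are superpositions of $e^{-iwV}$ with $w\ge0$. By (3.3) they pair only with $W^0_{-\alpha}$, so only their $e^{i\alpha\xi}$ components matter. That component of $\mathcal Te_k$ vanishes, so there is no quadratic term. With $\nu=\alpha\gamma$, that component of $\mathcal T^2e_\alpha$ is
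$$-\alpha^2f^2\int_0^1\!\!\int_0^1s^2u^2(1-u)^{1-i\nu}e^{-i\alpha Vus}\,du\,ds .$$
Pairing gives the stated formula, with
$$J(\nu)=\int_0^1\!\!\int_0^1\frac{s^2u^2(1-u)^{1-i\nu}}{(1+us)^{2+i\nu}}du\,ds=\iint_{0<u<v<1}\frac{u^2(1-v)^2}{(1-uv)^{2+i\nu}}du\,dv=\int_0^1\frac{m(w)\,dw}{(1-w)^{2+i\nu}}.$$
Here we substituted $v=1-s(1-u)$ and then $w=uv$, and
$$m(w)=\tfrac12w-2w^{3/2}+\tfrac32w^2-\tfrac12w^2\log w .$$

Put $q=1-w$. The function $m$ vanishes to third order at $q=0$, and it vanishes at $q=1$. Moreover,
$$\frac{d^3m}{dq^3}=(1-q)^{-1}-\tfrac34(1-q)^{-3/2}=\tfrac14-\tfrac18q-\cdots,$$
and all coefficients after the first are negative. Therefore $m=\sum_{n\ge4}b_n(q^3-q^n)$ with $0<b_n\lesssim n^{-5/2}$. Integrating term by term,
$$J(\nu)=\sum_{n\ge4}\frac{(n-3)b_n}{(2-i\nu)(n-1-i\nu)}.$$
Every term has positive imaginary part when $\nu>0$. Also $J(0)>0$, and $\nu^2J(\nu)\to-\sum(n-3)b_n<0$. ∎

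### 3.3 Matching the two layers

Let $(U,\alpha)$ be spectrally stable, and let $U=c$ at interior points $y_1<y_2$. Write
$$s_j=U'(y_j),\qquad\beta_j=U''(y_j),\qquad G_k(\cdot,y)=A(k,c)^{-1}\delta_y .$$
A *matched profile* consists of such a $c$, a number $\gamma\ne0$, and a nonzero pair $(F_1,F_2)$ as in Lemma 3.1, such that for all wavenumbers $k>0$
$$F_{j,k}=iks_jh_k(y_j),\qquad h_k:=\sum_{l=1}^2\frac{\beta_l}{s_l|s_l|}\varrho_k[F_l]\,G_k(\cdot,y_l).\tag{3.4}$$

In Theorem 1, let $n_0$ be the largest integer for which $c_*$ is an embedded eigenvalue at $n_0\alpha_*$. It exists by Lemma 2.2. Replacing $\alpha$ by $n_0\alpha$ preserves spectral stability and only restricts the perturbations. So we assume $n_0=1$.

**Proposition 3.3.** *Every spectrally stable pair close to $(U_*,\alpha_*)$ has a matched profile.*

*Proof.* It suffices to find matched profiles along a subsequence of any spectrally stable sequence $(U_n,\alpha_n)\to(U_*,\alpha_*)$. Let $\phi$ be as in Lemma 2.1(iii), with values $\phi_1=1$ and $\phi_2$ at the limiting points $y_1^*,y_2^*$. Using the limiting values of $s_j,\beta_j$, put
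$$\Lambda(b)=-2\pi i\alpha_*^4\big(\beta_1|s_1|+\beta_2|s_2|\,|b|^2b\,\phi_2\big),\qquad\Lambda=\Lambda(\phi_2).$$
Since $\beta_1\beta_2<0$ and $\phi_2$ is not real, $\Lambda\neq0$.

*Step 1: the pole.* Let $\delta=\delta_{y_1^*}$ and $B_n(c)=A_n(\alpha_n,c)+\delta\otimes\delta$. The limiting operator at $c_*$ is injective. Indeed, pairing a kernel element with $\phi$ shows that it vanishes at $y_1^*$, so it is a multiple of $\phi$ and hence zero.

So for large $n$, $B_n$ is invertible on a fixed closed upper half-disc centred at $c_*$. With $\eta_n=B_n^{-1}\delta$ and $d_n=1-\eta_n(y_1^*)$,
$$A_n(\alpha_n,c)^{-1}=B_n^{-1}+\eta_n\otimes\eta_n/d_n(c).\tag{3.5}$$
The functions $d_n$ are continuous, holomorphic inside, and zero-free by spectral stability. They converge uniformly to some $d_*$. We have $d_*\not\equiv0$, because eigenvalues are isolated. At $c_*$ the limit of $\eta_n$ is $\phi$. Hence $|d_*(c)|\lesssim|c-c_*|^{1/4}$.

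*Step 2: choice of $c$.* We claim that along a subsequence there are real $c_n\to c_*$ and a fixed $\varphi_0\in(-\pi,\pi)\setminus\{0\}$ such that
$$d_n(c_n)=a_n^2\Lambda e^{i\varphi_0},\qquad 0<a_n\to0.$$

Fix finitely many nonreal directions with angular gaps less than $\frac12$. If the claim fails, there is $r>0$ such that $d_n/\Lambda$ avoids these directions on $[c_*-r,c_*+r]$ for all large $n$. Then $\arg d_n$ varies by less than $\frac12$ on this segment. Put $m_n(\rho)=\int_0^\pi\log|d_n(c_*+\rho e^{i\varphi})|\,d\varphi$. Cauchy's theorem on a half-annulus gives
$$|m_n(\rho')-m_n(\rho)|\le\tfrac12\log(\rho'/\rho),\qquad 0<\rho<\rho'<r .$$

The positive harmonic functions $C-\log|d_n|$ are bounded at one interior point. By conformal mapping to a disc and the mean value property, they are bounded in $L^1$ of the half-annulus $r/4<|c-c_*|<r/2$. Thus $m_n(\rho_n')\ge-C$ for some $\rho_n'\in(r/4,r/2)$.

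It follows that $m_n(\rho)\ge\frac12\log\rho-C$ for $\rho<r/4$. But $\limsup_nm_n(\rho)\le\frac\pi4\log\rho+C$. These bounds conflict for small $\rho$, which proves the claim.

*Step 3: a fixed point.* Take $c=c_n$. By Lemma 3.2 there are $\gamma_1<\gamma_2$ of the same sign with
$$\arg J(\alpha_*\gamma_1)<\varphi_0<\arg J(\alpha_*\gamma_2).$$
Our unknowns are:

- $\gamma\in[\gamma_1,\gamma_2]$;
- $b$ in a small closed disc about $\phi_2$;
- $\mu\in[\mu_0^{-1},\mu_0]$, with $\mu_0$ large;
- real $F_1^\perp,F_2^\perp$ with modes $|k|\ge2\alpha$, satisfying $\|F_j^\perp\|_{H^{16}}\le a_n$ and $\|F_j^\perp\|_{H^3}\le a_n^{9/4}$.

With the $H^3$ topology this is a compact convex set. Put $a=\mu^{1/2}a_n$, and prescribe the first harmonics
$$F_{1,\alpha}=i\alpha s_1a,\qquad F_{2,\alpha}=i\alpha s_2ab.$$
Define $h_k$ by (3.4). Below, $o(1)$ is uniform on this set as $n\to\infty$.

For $k\ge2\alpha$ the inverses $A_n(k,c_n)^{-1}$ are uniformly bounded. This follows from (2.2) for large $k$, and from continuity and $n_0=1$ for the remaining $k$. Thus $|kG_k(y_j,y_l)|\lesssim1$.

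Let $\tilde F_j^\perp$ be the real function with coefficients $iks_jh_k(y_j)$ for $k\ge2\alpha$. It is $O(a)$ in $H^{16+1/4}$, and its coefficients are $O(k^3a^3)$. Splitting at $k=a^{-1/10}$ gives $\|\tilde F^\perp_j\|_{H^3}\lesssim a^{23/10}$. Interpolation gives $\|\tilde F_j^\perp\|_{H^{16}}=o(a)$. So $\tilde F_j^\perp$ satisfies the constraints.

For the first harmonic, (3.5) and Lemma 3.2 give
$$v_j:=a^{-1}h_\alpha(y_j)=\mu e^{-i\varphi_0}J(\alpha_*\gamma)\frac{\Lambda(b)}\Lambda\,\phi_j+o(1).$$
If the disc is small, the principal argument of $v_1$ is continuous. It is negative at $\gamma=\gamma_1$ and positive at $\gamma=\gamma_2$.

Let $\Pi$ be the nearest-point projection onto $[\gamma_1,\gamma_2]$. For large $n$,
$$(\gamma,b,\mu,F^\perp)\mapsto\big(\Pi(\gamma-\arg v_1),\ v_2/v_1,\ \mu/|v_1|,\ \tilde F^\perp\big)$$
is a continuous self-map of our set. Schauder's theorem gives a fixed point. The signs of $\arg v_1$ exclude the endpoints $\gamma_1,\gamma_2$. Hence $v_1=1$, $v_2=b$ and $\tilde F^\perp=F^\perp$, which is (3.4). ∎

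## 4. The approximate solution

From now on we fix a spectrally stable pair with a matched profile. No further smallness is used. By Galilean invariance we take $c=0$.

Let $W_j,M_j$ correspond to $F_j$, and let $h(\xi,y)=2\operatorname{Re}\sum_{k>0}h_ke^{ik\xi}$. By (3.4), the terms $i\pi\delta$ in $A$ cancel the terms $\pi F_k/k$ in $\varrho_k$. Thus
$$\Delta h_\xi=\mathrm{p.v.}\frac{U''h_\xi}U+\sum_j\frac{\beta_jM_j'}{s_j|s_j|}\delta_{y_j},\qquad s_jh_\xi(\xi,y_j)=F_j(\xi).\tag{4.1}$$

Choose cutoffs $\chi_j$ equal to $1$ near $y_j$, with small disjoint supports avoiding $y_0$ and the walls. Put $\chi=\chi_1+\chi_2$, $\ell=1+|\log|U||$, and
$$w=U^{-1}\Big(U''h-\sum_j\chi_j\beta_jh(\xi,y_j)\Big).$$
By (2.3), $\|h_k\|_k\lesssim k^{-16}$. Integrating the equation for $h_k$ away from $y_1,y_2$ gives
$$|h_k'|+|w_k|+|Uw_k'|\lesssim k^{-14}\ell.\tag{4.2}$$

For $r=-t$ large and $\xi=x+\gamma\log r$, define
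$$\omega_a=\sum_j\frac{\beta_j\chi_j}{s_jr}W_j(\xi,rU)+r^{-2}\theta(rU)\,w(\xi,y),\qquad\psi_a=\Delta^{-1}\omega_a .$$
Let $R=\partial_t\omega_a+\mathcal L\omega_a+\{\psi_a,\omega_a\}$. We write $\preceq$ for $\lesssim$ up to a power of $\log r$.

**Proposition 4.1.** *We have $\|\omega_a\|\lesssim r^{-3/2}$, $\|\omega_a\|_{W^{1,p}}\lesssim r^{-1/p}$, and*
$$\|\partial_x\omega_a\|_{L^\infty_xL^2_y}+\Big\|\partial_y\omega_a-\sum_j\frac{\beta_j\chi_jU'}{s_j}\partial_VW_j(\xi,rU)\Big\|_{L^\infty_xL^2_y}\preceq r^{-3/2},\tag{4.3}$$
$$\|\partial_x\psi_a-r^{-2}h_\xi\|_\infty\preceq r^{-7/3},\qquad\|\partial_y\psi_a\|_\infty\lesssim r^{-7/4}.\tag{4.4}$$
*Moreover $R=R_0+R_1$, where $R_1\in H_0^1$ has zero $x$-average and*
$$\|R_0\|\preceq r^{-25/8},\qquad\|\nabla R_1\|\preceq r^{-21/8}.\tag{4.5}$$

*Proof.* The bounds on $\omega_a$ and (4.3) follow directly from Lemma 3.1 and (4.2). So does $\|\omega_a\|_{L^{5/4}_yL_x^\infty}\lesssim r^{-9/5}$. The $x$-integral of the absolute gradient of the Dirichlet Green function is $O(1+|\log|y-y'||)$. This gives the bound on $\partial_y\psi_a$.

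Let $H_j$ be the primitive in $V$ of
$$\partial_\xi W_j-F_j\,\mathrm{p.v.}V^{-1}-M_j'\delta_0$$
that vanishes at $\pm\infty$. By Lemma 3.1 it is $O(|V|^{-1})$ for $|V|\ge1$ and $O(1+|\log|V||)$ for $|V|\le1$.

By (4.1), the function $v=\partial_x\psi_a-r^{-2}h_\xi$ satisfies
$$\Delta v=r^{-2}(\theta(rU)-1)w_\xi+r^{-2}\sum_j\frac{\beta_j\chi_j}{s_jU'}\partial_y\big[H_j(\xi,rU)\big]=f_0+\partial_yf_1,$$
where $\|f_i\|_{L^q_yL^\infty_x}\preceq r^{-2-1/q}$ for $1\le q<\infty$. Elliptic regularity gives $\|v\|_{H^1}\preceq r^{-5/2}$ and $\|v\|_{W^{1,3}}\preceq r^{-7/3}$. This proves (4.4).

The coefficient of $v$ on $e^{ikx}\sin(n\pi(y+1)/2)$ is $O\big((k^2+n^2)^{-1/2}\sum_i\|f_{i,k}\|_{L^1}\big)$. Hence $\|v\|_{H^{1/4}}\preceq r^{-3}$. By interpolation,
$$\|v\|_{L^2_xL^\infty_y}\lesssim\|v\|_{H^{5/8}}\preceq r^{-11/4}.$$

Equation (3.1) says that $(\partial_t+U\partial_x)\big(r^{-1}W_j(\xi,rU)\big)=r^{-2}F_j(1+\partial_VW_j)$. Therefore
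$$R=\big[\partial_t(r^{-2}\theta w)-U''v\big]+r^{-2}(\theta-1)Uw_\xi+\partial_y\psi_a\,\partial_x\omega_a+\Big[r^{-2}\sum_j\frac{\beta_j\chi_j}{s_j}F_j\partial_VW_j-\partial_x\psi_a\,\partial_y\omega_a\Big].$$
The two middle terms are $\preceq r^{-13/4}$ in $L^2$. So is the last bracket, by (4.3) and the following facts:

- $|F_j-U'h_\xi|\lesssim|U|\ell$ on $\operatorname{supp}\chi_j$;
- $V\partial_VW_j\in L^2$;
- $\|v\,\partial_y\omega_a\|\preceq r^{-11/4}r^{-1/2}$.

The first bracket has zero $x$-average. It is $\preceq r^{-3}$ in $H^{1/4}$, by the bound on $v$, by (4.2), and by the embedding $W^{1,1}(-1,1)\subset H^{1/4}(-1,1)$. Let $R_1$ be its spectral projection to $-\Delta\le r$. Then $\|\nabla R_1\|\preceq r^{3/8-3}$, and the rest of this bracket is $\preceq r^{-1/8-3}$ in $L^2$. ∎

## 5. The error over one change of scale

Call a Yudovich solution of (1.1) *admissible* if $\|U'+\omega\|_\infty\le\|U'\|_\infty+1$. This condition is preserved in time. The error $e=\omega-\omega_a$ and $\phi=\Delta^{-1}e$ satisfy
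$$\partial_te+\mathcal Le+\{\psi,e\}=-\{\phi,\omega_a\}-R.\tag{5.1}$$

Let $\mathcal H$ be the real space $L^2(\mathbb T\times\mathbb R)^2$ with norm $\|g\|^2=\sum_j|s_j|^{-1}\|g_j\|^2$. For large $T$, define the inner variables and the rescaled error by
$$\tau=t/T,\qquad X=x+\gamma\log T,\qquad Y=TU(y),\qquad(\mathcal B_Te)_j(X,Y)=T^{-1/2}\chi_j(y)e(x,y).$$
The operators $\mathcal B_T:L^2\to\mathcal H$ are uniformly bounded. A weak limit of $\mathcal B_{T_n}e_n$ as $T_n\to\infty$ has norm at most $\liminf\|e_n\|$.

Conversely, for $g\in C_c^\infty$ let $\mathcal B_T^{-1}g$ equal $T^{1/2}g_j(X,Y)$ near $y_j$ and zero elsewhere. Its norm tends to $\|g\|$.

Fix $\sigma\in(2,17/8)$ and put $u(T)=T^\sigma\mathcal B_Te(-T)$.

**Proposition 5.1.** *There is a constant $C_*$, and for each $\lambda>1$ a bounded operator $S$ on $\mathcal H$, both independent of $\sigma$, with the following property. Let $T_n\to\infty$, and let admissible solutions satisfy*
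$$\limsup T_n^\sigma\|e_n(-T_n)\|\le m<\infty,\qquad u_n(T_n)\rightharpoonup g^0.$$
*Then:*

*(i) $\limsup\ \sup_{-T_n\le t\le-T_n/\lambda}T_n^\sigma\|e_n(t)\|\le C_\lambda m$;*

*(ii) $u_n(T_n/\lambda)\rightharpoonup\lambda^{-\sigma}Sg^0$;*

*(iii) $\limsup T_n^\sigma\|e_n(-T_n/\lambda)\|\le C_*m+C_\lambda\|g^0\|$.*

Part (iii) is an inequality of Lasota–Yorke type. The essential point is that $C_*$ does not depend on $\lambda$.

*Proof.* We drop the index $n$. Other constants may depend on $\lambda$. Let $\Pi_K$, for $K=1,2,4,\dots$, project onto the modes $K\le|k|/\alpha<2K$.

**Step 1: a priori bounds.** Assume, as a bootstrap hypothesis, that $\|\nabla\phi\|_\infty\le T^{-2}$. Then (4.4) gives
$$\|\psi_x\|_\infty\lesssim T^{-2},\qquad\|\psi_y\|_\infty\lesssim T^{-7/4}.$$
On an interval $I=[t_0,t_1]\subset[-T,-T/\lambda]$, put
$$E=\sup_I\|e\|,\qquad Z_K=\|\nabla\Pi_K\phi\|_{L^2L^2}+K^{1/2}\|\nabla(\chi\Pi_K\phi)\|_{L^2L^2},\qquad Z=\sum_KZ_K,$$
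$$Q=\|\{\phi,\omega_a\}\|_{L^1L^2}+\|R_0\|_{L^1L^2}+\|\nabla R_1\|_{L^2L^2}.$$

The inequality $\sup_y|f|^2\le2\int|ff_y|\,dy$ gives $\|\chi\Pi_K\phi_x\|_{L^2_tL^2_xL^\infty_y}\lesssim Z_K$. Also $\|\nabla\phi\|_{L^2_xL^\infty_y}\lesssim\|e\|$. So (4.3) and (4.5) yield the first of the bounds
$$Q\lesssim(|I|/T)^{1/2}Z+T^{-1/3}E+o(T^{-\sigma}),\qquad E\lesssim\|e(t_0)\|+Z+Q.\tag{5.2}$$
The second follows from the energy identity for (5.1), which holds by renormalization. It uses (2.7) and $|\langle R_1,e\rangle|\le\|\nabla R_1\|\|\nabla\phi_{\neq}\|$.

We bound $Z_K$ by duality. Since $\|\nabla(\chi\Pi_K\phi)\|\lesssim\|\chi\Pi_Ke\|_{H^{-1}}+\|\Pi_K\phi\|$, it suffices to test $e$ against $q=q_1+K^{1/2}\chi q_2$, where $q_i=\Pi_Kq_i\in L^2H_0^1$ and $\|\nabla q_i\|_{L^2L^2}\le1$. By Lemma 2.3, the adjoint solution satisfies
$$\|z\|_{L^\infty L^2}+\|z\|_{L^2H^{-1}}\lesssim K^{-1/2},\qquad\|z_x\|\lesssim K^{1/2},\qquad\|z_y\|\lesssim K^{1/2}(1+|I|).$$
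By (2.5),
$$\int_I\langle e,q\rangle=\langle e,z\rangle(t_0)+\int_I\langle e,\{\psi,z\}\rangle-\int_I\langle\{\phi,\omega_a\}+R,z\rangle.\tag{5.3}$$
Hence
$$K^{1/2}Z_K\lesssim\|e(t_0)\|+K\big(|I|^2T^{-2}+|I|T^{-7/4}\big)E+Q.\tag{5.4}$$

If $K\le T^{3/2}$, split $I$ into $\lceil K^{1/2}\rceil$ equal parts, apply (5.4) on each, and sum the squares. This gives $Z_K\lesssim K^{-1/4}E+K^{-1/2}Q$. If $K>T^{3/2}$, use the trivial bound $Z_K\lesssim(T/K)^{1/2}E$. In both cases
$$Z_K\lesssim K^{-1/6}(E+Q).\tag{5.5}$$

Now let $|I|\le\delta T$. Use (5.4) for $K\le K_0$ and (5.5) for $K>K_0$. We obtain
$$Z\lesssim\|e(t_0)\|+\big(K_0^{1/2}(\delta^2+T^{-3/4})+K_0^{-1/6}\big)E+Q.$$
Choose $K_0$ large, then $\delta$ small, then $T$ large. With (5.2), this gives $E+Z+Q\lesssim\|e(t_0)\|+o(T^{-\sigma})$.

Finitely many iterations give this bound on the whole interval. The bootstrap closes because $e$ is bounded, so that for $2<s<\sigma$
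$$\|\nabla\phi\|_\infty\lesssim\|e\|_{L^s}\lesssim\|e\|^{2/s}=o(T^{-2}).$$
This proves (i). It also shows that
$$\psi_x=r^{-2}h_\xi+o(T^{-2})\quad\text{uniformly}.\tag{5.6}$$

**Step 2: the limit equation.** A hat denotes multiplication by $T^\sigma$. For $\tau\in[-1,-1/\lambda]$, pass to a subsequence with weak limits
$$\mathcal B_T\hat e\rightharpoonup g(\tau,X,Y),\qquad T^{1/2}\hat\phi_{\neq}(t,x,y_j)\rightharpoonup\Phi_j(\tau,X).$$
By (5.5), $\sum_K\|\Pi_K\partial_X\Phi_j\|_{L^2L^2}<\infty$. Put
$$\mathsf F_j=\tau^{-2}F_j(X+\gamma\log|\tau|),\qquad\mathsf W_j=(\partial_VW_j)(X+\gamma\log|\tau|,\,|\tau|Y).$$

Test (5.1) against $\mathcal B_T^{-1}\zeta$ with $\zeta\in C_c^\infty$. The high modes of $\hat\phi$ contribute uniformly little, by (5.5). Each fixed mode may be replaced by its value at $y_j$, because $|\phi_k(y)-\phi_k(y_j)|\le|y-y_j|^{1/2}\|\phi_k'\|$. Using (4.1), (4.3), (4.5) and (5.6), we obtain
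$$\partial_\tau g_j+Y\partial_Xg_j-\mathsf F_j\partial_Yg_j=\beta_j(1+\mathsf W_j)\partial_X\Phi_j.\tag{5.7}$$
The $\tau$-derivatives of these pairings are bounded in $L^2_\tau$. So $\mathcal B_T\hat e\rightharpoonup g$ at every $\tau$, and $g(-1)=g^0$.

We record a consequence. Suppose $z$ is bounded in $L^\infty L^2$ and $\mathcal B_Tz\rightharpoonup\zeta$ at every $\tau$. Then, on any subinterval,
$$-\int\langle\{\hat\phi,\omega_a\},z\rangle\,dt\longrightarrow\sum_j\frac{\beta_j}{|s_j|}\int\langle\mathsf W_j\partial_X\Phi_j,\zeta_j\rangle\,d\tau.\tag{5.8}$$
To see this, use (4.3) and make the same two reductions. The second costs $O(T^{-1/2})$ per mode, by the decay of $\partial_VW_j$. For each remaining mode, $\langle\mathsf W_je^{ikX},(\mathcal B_Tz)_j\rangle$ converges boundedly and pointwise in $\tau$. It therefore converges strongly in $L^2_\tau$, and (5.8) follows.

**Step 3: the limit of the duality identity.** Let $I'=[\tau_0,\tau_1]\subset[-1,-1/\lambda]$ and $I=TI'$. Suppose the sources $q$ take values in $H^2\cap H_0^1$, involve a fixed finite set of nonzero modes, and satisfy
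$$\|\nabla q\|_{L^2L^2}\lesssim1,\qquad\|\Delta q\|_{L^2L^2}\lesssim T.$$
Lemma 2.3 and one more differentiation of (2.4) give $\|\partial_y^iz\|\lesssim T^i$ for $i\le2$.

Thus $\mathcal B_Tz$ is bounded in $L^\infty H^2$. Its $\tau$-derivative is bounded in $L^2L^2_{\rm loc}$, by the bound on $\vartheta$. Along a subsequence, $\mathcal B_Tz\to\zeta$ in $C(I';H^1_{\rm loc})$. We claim that
$$\int_I\langle\hat e,q\rangle-\langle\hat e,z\rangle(t_0)\longrightarrow\sum_j\frac1{|s_j|}\int_{I'}\mathcal N_j(\zeta_j)\,d\tau,\tag{5.9}$$
where
$$\mathcal N_j(\zeta)=\beta_j\langle\mathsf W_j\partial_X\Phi_j,\zeta\rangle-\langle\mathsf F_jg_j,\zeta_Y\rangle .$$

In (5.3), the terms containing $R$ and $\psi_yz_x$ tend to zero. By (5.6) and (5.8), it remains to treat $\int\langle\hat e,r^{-2}h_\xi z_y\rangle$. Insert the cutoff $1-\theta(TU/L)$, with $L$ a large constant. The resulting part converges to the corresponding truncation of $\sum_j|s_j|^{-1}\int\langle\mathsf F_jg_j,\partial_Y\zeta_j\rangle$.

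We show that the complementary part is $O(L^{-1/2})+o(1)$. Put
$$b=\theta(TU/L)\,r^{-2}h/U,\qquad\tilde z=bz_y.$$
By (4.2),
$$|b|+|b_x|+T|b_t|\lesssim(LT)^{-1},\qquad|b_y|\lesssim L^{-1},\qquad\|b\|_{L^\infty_xL^2_y}\lesssim L^{-1/2}T^{-3/2}.$$
Consequently
$$\|\tilde z\|+\|\tilde z_x\|+T^{-1}\|\tilde z_y\|\lesssim L^{-1},\qquad\|\tilde z\|_{L^2_xL^1_y}\lesssim(LT)^{-1/2},\qquad\|(1-\chi)\tilde z\|\lesssim T^{-1}.$$
We also have
$$\theta(TU/L)r^{-2}h_\xi z_y=(\partial_t+U\partial_x)\tilde z-b_tz_y+b(U'z_x+\vartheta_y).$$
The last two terms are $O(L^{-1})$ in $L^1L^2$. For the first, integrate by parts and use (5.1):

- The endpoint terms, and the terms containing $\{\psi,\hat e\}$ and $\{\hat\phi,\omega_a\}$, are $O(L^{-1})$.
- The term containing $\chi U''\hat\phi_x$ is $O(L^{-1/2})$, by the $L^2_xL^1_y$ bound.
- The terms containing $(1-\chi)U''\hat\phi_x$ and $\hat R$ are $o(1)$.

Letting $L\to\infty$ proves (5.9).

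**Step 4: the equation for $\Phi$.** Let $k>0$ and $a\in C_c^\infty(\tau_0,\tau_1)$, and put
$$\zeta=e^{-ikX}\int_\tau^{\tau_1}a(\tau')e^{-ikY(\tau'-\tau)}d\tau'.$$
We claim that
$$\int_{I'}a\,\Phi_{j,k}\,d\tau=\sum_l\frac{G_k(y_l,y_j)}{|s_l|}\Big(\langle g_l,\zeta\rangle(\tau_0)+\int_{I'}\mathcal N_l(\zeta)\,d\tau\Big).\tag{5.10}$$

Choose $f_T\to\delta_{y_j}$ in $H^{-1}$ with $\|f_T\|\le T$. Apply Step 3 to
$$q=T^{-1/2}a(t/T)e^{-ikX}\Delta_k^{-1}f_T.$$
Use (2.6) with $c=c'/T$ and $\operatorname{Im}c'=1$. By (2.3), the continuity of $A^{-1}$ at $0$, and dominated convergence,
$$T^{1/2}\vartheta\to a(\tau)e^{-ikX}G_k(\cdot,y_j)\quad\text{in }L^2(I';H^1).$$
Since $z(t)=\int_t^{t_1}e^{-ikU(t'-t)}\vartheta(t')\,dt'$, the limit of $\mathcal B_Tz$ has components $G_k(y_l,y_j)\zeta$.

Lemma 2.3 also applies to $T\partial_tq$, so $T\partial_t\vartheta$ is bounded in $L^2H^1$. Integration by parts in $t'$ then gives $|z|\lesssim T^{-1/2}/|U|$. Hence the $L^2$ norm of $z$ on $\{|U|\ge L/T\}$ is $O(L^{-1/2})$. We may therefore pass to the limit in $\langle\hat e,z\rangle(t_0)$, which proves (5.10).

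**Step 5: uniqueness of the limit.** Consider any weakly continuous $g$, and any mean-zero $\Phi$ with $\sum_K\|\Pi_K\Phi_X\|_{L^2L^2}<\infty$, that satisfy (5.7) and (5.10) on all subintervals. We claim that
$$\sup_\tau\|g\|+\|\Phi_X\|_{L^2L^2}\le C_\lambda\|g(-1)\|.\tag{5.11}$$

On an interval $I'$ of length at most $\delta$, put $E'=\sup\|g\|$, $Z_K'=\|\Pi_K\Phi_X\|_{L^2L^2}$ and $Z'=\sum_KZ_K'$. In (5.10) we have $|G_k(y_l,y_j)|\lesssim k^{-1}$. Plancherel's theorem gives $\|\zeta\|\lesssim k^{-1/2}\|a\|$ and $\|\zeta_Y\|\lesssim k^{1/2}|I'|\,\|a\|$. Thus
$$K^{1/2}Z_K'\lesssim\|g(\tau_0)\|+K|I'|^2E'+\|\Phi_X\|_{L^1L^2}.$$
Subdividing as in Step 1 gives
$$Z'\lesssim\|g(\tau_0)\|+(K_0^{1/2}\delta^2+K_0^{-1/4})E'+\delta^{1/2}Z'.$$

It remains to show that $E'\lesssim\|g(\tau_0)\|+Z'$. The transport in (5.7) is an $L^2$ isometry, and $\|\mathsf W_j\partial_X\Phi_j\|_{L^1L^2}\lesssim Z'$.

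For the source $\Pi_K\Phi_X$, split $I'$ into $\lceil K^{1/2}\rceil$ equal parts. Let $\rho$ be its $L^2_\tau L^2_X$ norm on one part. On that part, its Duhamel integral $f$ for $\partial_\tau+Y\partial_X$ satisfies
$$\|f\|\lesssim K^{-1/2}\rho,\qquad\|f_Y\|\lesssim\rho,$$
again by Plancherel's theorem. Including $\mathsf F_j\partial_Y$ changes $f$ by at most $\int\|\mathsf F_jf_Y\|\lesssim K^{-1/2}\rho$. Summing over the parts gives a total of $O(K^{-1/4}Z_K')$, which proves the bound on $E'$.

Choosing $K_0$ large and $\delta$ small, and iterating, proves (5.11).

The limit problem is therefore linear, independent of $\sigma$, and has at most one solution. Every $g^0\in\mathcal H$ occurs as a limit: take $e(-T)=T^{-\sigma}\mathcal B_T^{-1}g'$, with $g'\in C_c^\infty$ converging slowly to $g^0$. So
$$(Sg^0)(X,Y)=\lambda^{1/2}g(-1/\lambda,\,X+\gamma\log\lambda,\,\lambda Y)$$
defines a bounded operator, and (ii) holds.

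**Step 6: proof of (iii).** By (5.5), choose $K_0=K_0(\lambda)$ so that the blocks $K>K_0$ contribute at most $m+o(1)$ to $\|\nabla\hat\phi_{\neq}\|_{L^2L^2}$. The spectral part $-\Delta>T^2$ contributes $O(T^{-1/2})$.

The norm of the remaining part equals $\int\langle\hat e,q\rangle$ for some $q$ as in Step 3 with $\|\nabla q\|_{L^2L^2}\le1$. Lemma 2.3 gives $\|z(-T)\|\le C_1$, where $C_1$ is independent of $\lambda$ and $K_0$. By (5.9) and (5.11),
$$\limsup\|\nabla\hat\phi_{\neq}\|_{L^2L^2}\le(C_1+1)m+C_\lambda\|g^0\|.$$
The energy identity gives
$$\|\hat e(-T/\lambda)\|^2\le m^2+\|U'''\|_\infty\|\nabla\hat\phi_{\neq}\|_{L^2L^2}^2-2\int\langle\{\hat\phi,\omega_a\},\hat e\rangle+o(1).$$
By (5.8) with $z=\hat e$, and by (5.11), the limit of the last integral is at most $C_\lambda\|g^0\|^2$ in absolute value. This proves (iii). ∎

## 6. Proofs of the theorems

**Finitely many expanding directions.** Fix $\lambda>1$ with $\lambda^2\ge2C_*$. Let $g^i\rightharpoonup0$ in $\mathcal H$, with $\|g^i\|\le1$. By the construction in Step 5 and weak lower semicontinuity, there are $T_i\to\infty$ and admissible solutions with
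$$T_i^\sigma\|e_i(-T_i)\|\le1+\tfrac1i,\qquad\|u_i(T_i)-g^i\|\le\tfrac1i,\qquad T_i^\sigma\|e_i(-T_i/\lambda)\|\ge\|Sg^i\|-\tfrac1i.$$
Proposition 5.1(iii) gives $\limsup\|Sg^i\|\le C_*$. So the essential norm of $S$ is at most $\lambda^2/2$.

The spectrum of $S$ of modulus at least $\lambda^2$ therefore consists of finitely many eigenvalues of finite multiplicity. Choose $\sigma\in(2,17/8)$ so that none has modulus $\lambda^\sigma$.

Put $\tilde S=\lambda^{-\sigma}S$, and let $P$ be its finite-rank spectral projection for the exterior of the unit circle. For some $\kappa\in(\frac12,1)$,
$$\|\tilde S^j(1-P)\|+\|\tilde S^{-j}P\|\lesssim\kappa^j .$$
By density, choose a linear map $\iota:\operatorname{ran}P\to C_c^\infty$ with $P\iota=\mathrm{Id}$.

**One long step.** Consider a sequence as in Proposition 5.1, with $m=1$ and $\|Pg^0\|\le\eta$. Let
$$m_j=\limsup(T_n/\lambda^j)^\sigma\|e_n(-T_n/\lambda^j)\|.$$
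Repeated use of the proposition gives $m_{j+1}\le\frac12m_j+C\|\tilde S^jg^0\|$. Hence $m_N\le CN\kappa^N+C_N\eta$.

Choose $N$ so that $CN\kappa^N\le\frac14$ and so that $\mathcal M=\tilde S^N|_{\operatorname{ran}P}$ satisfies $\|\mathcal M^{-1}\|\le\frac12$. Then choose $\eta>0$ with $C_N\eta\le\frac14$ and $\|\iota\|\eta\le\frac12$. Put $L=\lambda^N$.

Arguing by contradiction with weakly convergent subsequences, we find $T_0$ and $C$ with the following property. If $T\ge T_0$ and an admissible solution satisfies
$$T^\sigma\|e(-T)\|\le1,\qquad\|Pu(T)\|\le\eta,\tag{6.1}$$
then
$$(T/L)^\sigma\|e(-T/L)\|\le1,\qquad\|Pu(T/L)-\mathcal MPu(T)\|\le\eta,\qquad\sup_{[-T,-T/L]}|t|^\sigma\|e\|\le C.\tag{6.2}$$

**Shooting.** Let $T=L^nT_0$ with $n$ large. For $v$ in the closed ball of radius $\eta$ in $\operatorname{ran}P$, solve (1.1) with
$$\omega(-T)=\omega_a(-T)+T^{-\sigma}\mathcal B_T^{-1}\iota v.\tag{6.3}$$
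These data are admissible, satisfy (6.1), and are $O(T^{-1/p})$ in $W^{1,p}$.

The vectors $v_j=Pu(T/L^j)$ depend continuously on $v=v_0$, by the stability of Yudovich solutions. Let $d_j$ be the radial retraction of $v_{j+1}-\mathcal Mv_j$ onto the same ball. The map
$$v\mapsto-\sum_{j=0}^{n-1}\mathcal M^{-j-1}d_j$$
sends the ball continuously into itself. Take a Brouwer fixed point.

Suppose (6.1) holds at the scales $T/L^i$ for all $i\le j$, where $j<n$. By (6.2), the retraction is inactive in $d_0,\dots,d_j$. Hence
$$v_{j+1}=-\sum_{i=j+1}^{n-1}\mathcal M^{j-i}d_i,\qquad\|v_{j+1}\|\le\eta.$$
So (6.1) also holds at $T/L^{j+1}$. By induction,
$$\|\omega(t)-\omega_a(t)\|\le C|t|^{-\sigma}\qquad\text{for }-L^nT_0\le t\le-T_0,\tag{6.4}$$
with $C$ and $T_0$ independent of $n$.

**Proof of Theorem 1(b) and (c).** By (4.4) and (6.4),
$$\|\psi_x(t)\|=t^{-2}\|h_\xi\|+O(|t|^{-\sigma}).$$
Here $\sigma>2$, and $h_\xi\ne0$ by (4.1). So at some fixed time $-T_1$ we have $\|\psi_x\|\ge2\varepsilon_0>0$ for all large $n$. Meanwhile the data (6.3) tend to zero in $W^{1,p}$. Approximating each datum by a smooth one and translating time gives (b).

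The vorticities of these solutions are uniformly bounded. Along a subsequence they converge weakly-$*$, with locally uniform convergence of the velocities, to a Yudovich solution on $(-\infty,-T_0]$. The limit satisfies the bound in (6.4) for all $t\le-T_0$, which gives (c). ∎

**Proof of Theorem 2.** By Lemma 2.2, the wavenumbers carrying an eigenvalue or embedded eigenvalue form a set that is closed in $(0,\infty)$ and bounded above. So $\alpha_*$ exists.

Eigenvalues are the isolated zeros of a holomorphic Wronskian, so they persist under small changes of $(U,k)$. Hence there is none at $\alpha_*$, and there is an embedded eigenvalue $c_*$. Lemma 2.1(i) gives $0<c_*<\max U$. Thus $U=c_*$ at two interior points, and by hypothesis $U''$ does not vanish at both.

Every pair $(U,\alpha)$ with $\alpha>\alpha_*$ is spectrally stable, and spectral stability is open. Theorem 1 now gives the conclusion.

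For the example, consider first $U=\cos2y$. Its inflection value is $0$, and $-U''/U=4$. The lowest Dirichlet eigenvalue of $-\partial_y^2-4$ is $\pi^2/4-4<0$.

We use Lin's theorem [L03]. Suppose $K=-U''/(U-U_s)$ is positive and bounded for an inflection value $U_s$, and $-\partial_y^2-K$ has lowest Dirichlet eigenvalue $-k_s^2<0$. Then there is an eigenvalue at every $k\in(0,k_s)$.

So $\cos2y-\cos2$ has an eigenvalue, and it persists when $\mu\sin\pi y$ is added. The perturbed profile is a jet. Its second derivative has exactly two zeros, located at $y=\pm\pi/4+O(\mu)$. At these points
$$U=-\cos2+\mu(1-\pi^2/4)\sin\pi y,$$
and the two values differ for small $\mu\neq0$. ∎
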